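\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\def\Ric{\mathop{\mathrm{Ric}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\av{\mathop{\mathrm{av}}\nolimits}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Id{\mathrm{Id}}
\def\CP{\mathbb{CP}}

\begin{document}
\title[Short Closed Geodesics and Complex Projective Space]
{Short Closed Geodesics and\\ Complex Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53C22; Secondary 53C20, 53C24, 58E10.}
\keywords{Closed geodesic, Ricci curvature, Fubini--Study metric, Zoll metric.}
\begin{abstract}
We consider complete Riemannian $m$-manifolds with non-zero second homotopy
group and Ricci curvature at least $m+2$. We show that each of them has a closed
geodesic of length less than $\pi$, with the sole exception of complex
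projective space with its Fubini--Study metric.
\end{abstract}
\maketitle

\section{Introduction}
Suppose $M$ is a complete connected smooth Riemannian manifold of dimension
$m\geq2$. By a {\em closed geodesic\/} we shall mean a non-constant periodic
geodesic. On $\CP_n$, where $m=2n$, let us scale the Fubini--Study metric to have
holomorphic sectional curvature~$4$. Along a unit speed geodesic $\gamma$, the
Jacobi operator on the normal bundle is then
\begin{equation}\label{model}
\Id+3\,e\otimes e,\qquad\mbox{where }e=J\gamma'\mbox{ is parallel}.
\end{equation}
Hence the Ricci curvature is $m+2$. Every geodesic is closed, with least
period~$\pi$.

It is an old question to what extent the lengths of its closed geodesics single
out this metric~\cite{besse}. We shall prove that, given a lower bound on the
Ricci curvature, the length of the shortest one already does so.

\begin{theorem}\label{maintheorem}
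Suppose $M$ is a complete connected Riemannian manifold of dimension $m\geq2$
with $\Ric\geq m+2$ and $\pi_2(M)\not=0$. Then either $M$ has a closed geodesic
of length strictly less than $\pi$, or $m=2n$ and $M$ is isometric to $\CP_n$
with its Fubini--Study metric.
\end{theorem}

Equivalently, if $\ell$ is the length of a shortest closed geodesic on a compact
manifold with $\pi_2\not=0$, then
\[\ell^2\min\Ric\leq(m+2)\pi^2,\]
and equality holds just for multiples of the Fubini--Study metric. Thus $\CP_n$
has an extremal property like that of the sphere in the theorems of
Myers~\cite{myers} and Cheng~\cite{cheng}. No complex structure is assumed, nor
any bound on the sectional curvature, volume, or conjugate radius. The
topological hypothesis is needed, since a round sphere with $m\geq3$ and
$\Ric=m+2$ has $\ell>\pi$. It is satisfied whenever $b_2(M)\not=0$, because
$\pi_1(M)$ is finite, and so by every K\"ahler or symplectic manifold.

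We shall obtain Theorem~\ref{maintheorem} from a stronger statement. A
{\em sweep-out\/} is a continuous path of loops that starts and ends at a
constant loop. It defines a map from the $2$-sphere.

\begin{theorem}\label{sweepouts}
Suppose $M$ is complete and simply-connected with $\Ric\geq m+2$ and is not
isometric to $\CP_n$. Then every class in $\pi_2(M)$ is represented by a
sweep-out all of whose loops have length less than~$\pi$.
\end{theorem}

Here are two consequences. The first is immediate.

\begin{corollary}\label{zoll}
Suppose all geodesics of a metric on $\CP_n$ are closed with least period $\pi$.
If $\Ric\geq2n+2$, then the metric is isometric to the Fubini--Study metric.
\end{corollary}

\begin{corollary}\label{lowdimensions}
Suppose $M$ is complete with $\Ric\geq m+2$ and has no closed geodesic shorter
than~$\pi$. If $m=4$, then $M$ is homeomorphic to $S^4$ or isometric to $\CP_2$.
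If $m=5$, then $M$ is diffeomorphic to~$S^5$.
\end{corollary}

The linearisation of our opening question concerns symmetric $2$-tensors whose
integrals over the closed geodesics of $\CP_n$ vanish. For $n\geq2$,
Tsukamoto~\cite{t} showed that these are Lie derivatives of the metric (see
also~\cite{gg}), and Eastwood and Goldschmidt~\cite{eg} proved the corresponding
result in every valence. Kiyohara~\cite{kiyohara} treated metrics with closed
geodesics that are close to the standard one. The recent preprint~\cite{openai}
settles the Blaschke conjecture, where the injectivity radius is assumed to equal
the diameter. In all this work the hypothesis bears on every geodesic at once.
In Theorem~\ref{maintheorem}, that all geodesics are closed is part of the
conclusion.

Under lower bounds on sectional curvature, upper bounds for $\ell$ come from the
Morse--Schoenberg comparison (see~\cite{btz}). The corresponding
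characterisation of the round sphere is due to Toponogov~\cite{top} for surfaces
and to Itokawa and Kobayashi~\cite{ik} in general. Under the assumption
$\Ric\geq m-1$, Rotman~\cite{rotman} and Rademacher~\cite{rademacher} found
bounds for $\ell$ that are linear in~$m$. When $\pi_2\not=0$ the index estimate
used in~\cite{rademacher} gives $\ell\leq2\pi$, which
Theorem~\ref{maintheorem} replaces by $\pi\sqrt{(m+2)/(m-1)}$. The constant $m+2$
occurs in Hartman's injectivity radius estimate~\cite{hartman}, but there the
sectional curvature is assumed to be at most~$4$. Among K\"ahler manifolds with
$\Ric\geq2n+2$, it is known that $\CP_n$ has the largest
volume~\cite{fujita,zhang}. For $n\geq2$ it does not have the largest diameter,
as $(\CP_1)^n$ shows.

There are two things that we do not prove. We cannot remove the curvature
hypothesis from Corollary~\ref{zoll}, although for $n\geq2$ it is expected to be
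superfluous. Nor do we obtain an analogue of Theorem~\ref{maintheorem} for the
quaternionic projective spaces or the Cayley plane. The obstacle is described at
the end of~\S\ref{indexone}.

Our plan is as follows. A class in $\pi_2(M)$ produces a closed geodesic of index
at most one, so its index form is non-negative on a hyperplane. In order that
only the Ricci curvature should appear, we need a collection of fields in this
hyperplane that treats all normal directions equally at every point. We construct
one in \S\ref{algebra}, adapting Hersch's device~\cite{hersch} of balancing by
M\"obius transformations. This gives the length bound in \S\ref{indexone}. In
\S\ref{local} the same fields show that, in the extremal case, a
finite-dimensional reduction of the energy satisfies the strong maximum
principle. In \S\ref{global} we combine this with Hofer's
description~\cite{hofer} of a mountain pass, and an open-and-closed argument in
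the spirit of~\cite{ik}, to show that every geodesic is extremal.

\section{Some linear algebra}\label{algebra}
Fix an integer $N\geq1$, later to be $m-1$, and $h\in{\mathrm{SO}}(N)$. Let
$\mathcal H$ be the space of maps $W:{\mathbb R}\to{\mathbb R}^N$, locally of
Sobolev class $H^1$, such that
\[W(t+\pi)=hW(t).\]
We shall call them {\em fields}. For a function $f$ on $[0,\pi]$ write
$\av f=\frac1\pi\int_0^\pi f\,dt$.

Choose a real skew matrix $A$ of operator norm at most $1$ with $e^{\pi A}=h$.
Then $\Omega=-iA$ is Hermitian, its entries are purely imaginary, and its
eigenvalues lie in $[-1,1]$. Set
\[B=\tfrac12(\Id-\Omega)^{1/2}.\]
Regard ${\mathbb E}={\mathbb R}^N\oplus{\mathbb C}^N$ as a real Euclidean space
of dimension $3N$ and define a linear map $\Psi:{\mathbb E}\to{\mathcal H}$ by
\[\Psi(u,\zeta)(t)=
e^{tA}\Big(\tfrac{\sqrt3}{2}\,u+\Re\big(e^{2it}B\zeta\big)\Big).\]
By a {\em frame of type $0$\/} we shall mean the list of fields
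$\Psi\xi_1,\ldots,\Psi\xi_{3N}$, where the $\xi_\alpha$ form an orthonormal basis
of~${\mathbb E}$. For a unit vector $\eta\in{\mathbb E}$, a {\em frame of type
$\eta$\/} is a list
\[\Psi\xi_1,\;\ldots,\;\Psi\xi_{3N-1},\;(\cos2t)\Psi\eta,\;(\sin2t)\Psi\eta,\]
where the $\xi_\alpha$ form an orthonormal basis of~$\eta^\perp$.

\begin{lemma}\label{frames}
Suppose $(Z_\alpha)$ is a frame of type $\eta$, where $\eta$ is zero or a unit
vector. Then
\[\sum_\alpha Z_\alpha(t)\otimes Z_\alpha(t)=\Id\quad\mbox{and}\quad
\sum_\alpha\av\big(|Z_\alpha'|^2-|Z_\alpha|^2\big)=4\av|\Psi\eta|^2.\]
Moreover $4\av|\Psi\eta|^2\leq3$, with equality only if $\eta=(e,0)$ for a unit
vector $e\in{\mathbb R}^N$.
\end{lemma}
\begin{proof}
Suppose firstly that $\eta=0$. The two sums do not depend on the orthonormal
basis. If $e_j$ is the standard basis of ${\mathbb R}^N$, we may therefore take
the fields to be $\frac{\sqrt3}2e^{tA}e_j$ together with the real and imaginary
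parts of $e^{it(\Omega+2)}Be_j$. As $B$ commutes with $A$, the first sum is
$\frac34\Id+\Re(B^2)=\Id$. Since $\tr\Omega^3=0$, we also have
\begin{align*}
\sum_\alpha|Z_\alpha'|^2
&=\tfrac34\tr\Omega^2+\tfrac14\tr\big((\Omega+2)^2(\Id-\Omega)\big)\\
&=\tfrac34\tr\Omega^2+\tfrac14\tr(4\,\Id-3\Omega^2-\Omega^3)=N,
\end{align*}
so the second sum vanishes.

A frame of type $\eta\not=0$ is obtained from one of type $0$ by replacing
$G=\Psi\eta$ by $(\cos2t)G$ and $(\sin2t)G$. This leaves the first sum unchanged
and adds $4\av|G|^2$ to the second. Finally,
\[\av|\Psi(u,\zeta)|^2=\tfrac34|u|^2+\tfrac12|B\zeta|^2
\leq\tfrac34|u|^2+\tfrac14|\zeta|^2.\qedhere\]
\end{proof}

Next we move these frames by M\"obius transformations. For $a\in{\mathbb C}$
with $|a|\leq1$, put
\[\phi_a(t)=|1-ae^{-2it}|\quad\mbox{and}\quad s_a(t)=t+\arg(1-ae^{-2it}),\]
where the argument lies in $(-\pi/2,\pi/2)$ and is defined wherever
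$\phi_a\not=0$. For a smooth field $Z$, set
\[(T_aZ)(t)=\phi_a(t)\,Z(s_a(t)),\]
with the value $0$ where $\phi_a(t)=0$. Since $s_a(t)-t$ is bounded, $(T_aZ)(t)$
is jointly continuous in $t$ and $a$ for $|a|\leq1$. Notice that $T_0Z=Z$. If
$a=e^{2it_0}$ lies on the unit circle, then for $t_0<t<t_0+\pi$ we have
\begin{equation}\label{boundary}
\phi_a(t)=2\sin(t-t_0),\qquad s_a(t)=t_0+\pi/2,\qquad e^{2is_a(t)}=-a.
\end{equation}

\begin{lemma}\label{moebius}
For $|a|\leq1$ and any smooth field $Z$, we have $T_aZ\in{\mathcal H}$ and
\[\av\big(|(T_aZ)'|^2-|T_aZ|^2\big)=(1-|a|^2)\av\big(|Z'|^2-|Z|^2\big).\]
\end{lemma}
\begin{proof}
The function $\phi=\phi_a$ has period $\pi$ and $s=s_a$ satisfies
$s(t+\pi)=s(t)+\pi$. When $|a|=1$ both assertions now follow from
(\ref{boundary}), each side of the identity being zero. When $|a|<1$, write
$c=1-|a|^2$. Direct differentiation gives
\[s'=c/\phi^2\quad\mbox{and}\quad\phi''+\phi=c^2/\phi^3.\]
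After an integration by parts, the left hand side is the average of
\[\phi^2(s')^2\,|Z'\circ s|^2-\phi(\phi''+\phi)\,|Z\circ s|^2
=c\,s'\,\big(|Z'|^2-|Z|^2\big)\circ s,\]
and it remains to change variables.
\end{proof}

\begin{proposition}\label{balancing}
Suppose $\lambda:{\mathcal H}\to{\mathbb R}$ is linear and continuous for the
supremum norm. Then there are $a$ with $|a|\leq1$ and a frame $(Z_\alpha)$ such
that $\lambda(T_aZ_\alpha)=0$ for all~$\alpha$.
\end{proposition}
\begin{proof}
Define $\xi(a)\in{\mathbb E}$ by
$\langle\xi(a),\xi\rangle=\lambda(T_a\Psi\xi)$ for all $\xi\in{\mathbb E}$, and
let
\[F(a)=\lambda\big(T_a((\cos2t)\Psi\xi(a))\big)
+i\lambda\big(T_a((\sin2t)\Psi\xi(a))\big).\]
This is a continuous function on the closed unit disc. By (\ref{boundary}),
\[F(a)=-a\,|\xi(a)|^2\quad\mbox{when }|a|=1.\]
If $F$ had no zero, then $-F/|F|$ would retract the disc onto its boundary. So
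there is $a$ with $F(a)=0$. If $\xi(a)=0$, take a frame of type $0$. Otherwise,
take a frame of type $\xi(a)/|\xi(a)|$.
\end{proof}

Now suppose $R(t)$ is a piecewise continuous family of real symmetric
$N\times N$ matrices on $[0,\pi]$ and consider the quadratic form
\[I(W)=\av\big(|W'|^2-\langle RW,W\rangle\big)\]
on~${\mathcal H}$. For a frame of type $\eta$, Lemmas~\ref{frames}
and~\ref{moebius} give
\begin{equation}\label{trace}
\sum_\alpha I(T_aZ_\alpha)
=4(1-|a|^2)\av|\Psi\eta|^2-\av\big(\phi_a^2(\tr R-N)\big),
\end{equation}
in which $R$ enters only through its trace. Since $\av\phi_a^2=1+|a|^2$, it
follows for $\epsilon\geq0$ that
\begin{equation}\label{key}
\tr R\geq N+3-\epsilon\quad\Longrightarrow\quad
\sum_\alpha I(T_aZ_\alpha)\leq-6|a|^2+2\epsilon.
\end{equation}
The two lemmas also show that the fields $T_aZ_\alpha$ are bounded in
$H^1[0,\pi]$ by a constant depending only on~$N$.

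\section{Closed geodesics of index at most one}\label{indexone}
With (\ref{model}) in mind, let us call the pair $(R,h)$ {\em standard\/} if
there is a unit vector $e\in{\mathbb R}^N$ such that
\[R(t)=\Id+3\,e\otimes e\enskip\mbox{for all }t,\qquad he=e,\qquad
h=-\Id\mbox{ on }e^\perp.\]

\begin{lemma}\label{standard}
Suppose $(R,h)$ is standard. Then $I$ has index one, $I(e)=-4$, and the null
space $\mathcal J$ of $I$ has dimension~$2N$. For any choice of $A$, the map
$\Psi$ sends $(e,0)$ to $\frac{\sqrt3}2e$ and sends the hyperplane $(e,0)^\perp$
onto~$\mathcal J$.
\end{lemma}
\begin{proof}
The first assertions follow from Fourier expansion, which also shows that
$\mathcal J$ is spanned by
\[(\cos2t)e,\quad(\sin2t)e,\quad(\cos t)u,\quad(\sin t)u\qquad(u\perp e).\]
Since $e^{i\pi\Omega}=h$ and the eigenvalues of $\Omega$ lie in $[-1,1]$, we have
$Ae=0$ and $A^2=-\Id$ on~$e^\perp$. For $u\perp e$, the field $\Psi(u,0)$ is
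therefore $\frac{\sqrt3}2((\cos t)u+(\sin t)Au)$. Now split ${\mathbb C}^N$ into
eigenspaces of~$\Omega$. The $0$-eigenspace ${\mathbb C}e$ yields $(\cos2t)e$ and
$(\sin2t)e$. The $(-1)$-eigenspace consists of the vectors $u+iAu$ for
$u\perp e$ and yields the fields $(\cos t)u-(\sin t)Au$. The $1$-eigenspace is
annihilated by~$B$.
\end{proof}

\begin{proposition}\label{equality}
Suppose $R$ is continuous, $\tr R\geq N+3$, and $I$ has index at most one. Then
$(R,h)$ is standard.
\end{proposition}
\begin{proof}
Let $\lambda$ be the $L^2$ inner product with an eigenfield for the lowest
eigenvalue of~$I$. The remaining eigenvalues are non-negative. Hence $I(W)\geq0$
for $W\in\ker\lambda$, with equality only if $W''+RW=0$. Choose $a$ and
$(Z_\alpha)$ by Proposition~\ref{balancing}. From (\ref{key}) we see that $a=0$
and that every $Z_\alpha$ solves $W''+RW=0$. From (\ref{trace}) and
Lemma~\ref{frames}, the frame has type $(e,0)$ for a unit vector~$e$.

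Write $\tilde R=e^{-tA}Re^{tA}$. For an integer $j$ and $w\in{\mathbb C}^N$, the
function $e^{it(\Omega+j)}w$ solves $W''+RW=0$ if and only if
$\tilde R(t)w=(\Omega+j)^2w$ for all~$t$. Thus,
\[\tilde Ru=\Omega^2u\enskip(u\perp e),\qquad
\tilde Re=(\Omega+2)^2e,\qquad\tilde RB=(\Omega+2)^2B.\]
The imaginary part of the second equation says that $\Omega e=0$. With
$\Pi=e\otimes e$, the first two equations now read $\tilde R=\Omega^2+4\Pi$.
Substituting into the third and multiplying on the right by $B$ gives
\[0=(\Pi-\Omega-\Id)(\Id-\Omega)=\Pi-\Id+\Omega^2.\]
So $\Omega^2=\Id-\Pi$, whence $h=e^{i\pi\Omega}$ has the required form. Also
$\tilde R=\Id+3\Pi$. This commutes with $A$, and so $R=\tilde R$.
\end{proof}

Suppose $M$ is oriented, let $N=m-1$, and let
$\gamma:{\mathbb R}/\pi{\mathbb Z}\to M$ be a closed geodesic of speed~$v$, hence
of length~$v\pi$. In a parallel orthonormal basis of the normal bundle, the
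Jacobi operator is a family $R(t)$ with $\tr R=\Ric(\gamma',\gamma')$, and the
periodic normal fields form the space $\mathcal H$ for some
$h\in{\mathrm{SO}}(N)$. The Morse index of $\gamma$ in the free loop space is the
index of~$I$. We shall say that $\gamma$ is {\em standard\/} if $v=1$ and $(R,h)$
is standard.

\begin{theorem}\label{lengthbound}
Suppose $M$ is oriented with $\Ric\geq m+2$. A closed geodesic of length at least
$\pi$ and index at most one is standard. In particular, its length is exactly
$\pi$ and its index is exactly one.
\end{theorem}
\begin{proof}
We have $\tr R\geq v^2(N+3)$ and $v\geq1$. Proposition~\ref{equality} shows that
$(R,h)$ is standard. Then $\tr R=N+3$, which forces $v=1$.
\end{proof}

\begin{proposition}\label{recognition}
Suppose $M$ is compact and simply-connected and every unit tangent vector is the
initial velocity of a standard closed geodesic. Then $M$ is isometric
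to~$\CP_n$.
\end{proposition}
\begin{proof}
The Jacobi operator is parallel along every geodesic. It is well known that this
makes the curvature tensor parallel (see~\cite[Chapter~2]{besse}), so $M$ is a
symmetric space. Its sectional curvatures lie in $[1,4]$, so it has rank one. If
$m=2$ it is the sphere of curvature $4$, namely $\CP_1$. If $m>2$, its Jacobi
operators have eigenvalues $1$ and $4$, the latter being simple. Of the compact
simply-connected symmetric spaces of rank one, only $\CP_n$ has this property.
\end{proof}

Proposition~\ref{equality} is special to index one. The closed geodesics of
quaternionic projective space have index $3$ and $\tr R=N+9$. However, for $N$
odd the pair $R={\mathrm{diag}}(16,1,\ldots,1)$ and
$h={\mathrm{diag}}(1,-1,\ldots,-1)$ also has index $3$, and its trace is $N+15$.
Replacing $16$ by $64$ gives a similar example for the Cayley plane.

\section{The energy near a standard geodesic}\label{local}
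Throughout this section and the next, $M$ is compact and simply-connected with
$\Ric\geq m+2$.

\subsection{Broken geodesics}\label{broken}
Let $\Lambda$ be the space of $H^1$ loops
$\gamma:{\mathbb R}/\pi{\mathbb Z}\to M$, with energy $E(\gamma)=\av|\gamma'|^2$,
and write $\Lambda^{<c}=\{E<c\}$. A loop has length at most $\pi\sqrt E$, with
equality for constant speed. We recall the usual finite-dimensional model,
referring to \cite[\S16]{milnor} and \cite{bott,klingenberg} for details.

Fix $b>1$ and an integer $r$ so large that $\pi\sqrt{b/r}$ is less than the
injectivity radius. Let $t_i=i\pi/r$ and let $X\subset\Lambda^{<b}$ consist of
the loops that are geodesic on each $[t_i,t_{i+1}]$. By means of the vertices
$\gamma(t_i)$ we identify $X$ with an open subset of~$M^r$. The function $E$ is
smooth on $X$ and $\{E\leq c\}\subset X$ is compact for $c<b$. There is a
deformation retraction of $\Lambda^{<b}$ onto $X$ that does not increase~$E$. For
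$w=(w_i)\in T_\gamma X$, the differential and the covariant Hessian are
\begin{align}
dE(w)&=\frac2\pi\sum_i\langle\gamma'(t_i-)-\gamma'(t_i+),w_i\rangle,
\label{first}\\
\nabla^2E(w,w)&=2\min_Y\,\av\big(|Y'|^2-\langle R(Y,\gamma')\gamma',Y\rangle\big).
\label{second}
\end{align}
Here $Y$ runs over the periodic $H^1$ vector fields along $\gamma$ with
$Y(t_i)=w_i$, and the minimum is attained by the broken Jacobi field. The
critical points of positive energy are the closed geodesics, with the same index
and nullity as in~$\Lambda$. The null vectors are the vertex values of periodic
Jacobi fields.

Near a critical point $\gamma_0$ of index $k$, the splitting lemma of Gromoll and
Meyer~\cite[Lemma~1]{gm} provides smooth coordinates $(z,p,q)$ centred at
$\gamma_0$, with $p\in{\mathbb R}^k$, in which
\begin{equation}\label{splitting}
E=E(\gamma_0)+f(z)-|p|^2+|q|^2.
\end{equation}
The function $f$ vanishes at $0$ along with its first and second derivatives, and
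the null space at $\gamma_0$ is $\{dp=dq=0\}$. The critical point need not be
isolated. If $\gamma_0$ is standard, then $E(\gamma_0)=1$ and $k=1$. By
Lemma~\ref{standard} the null space then comes from
${\mathcal J}\oplus{\mathbb R}\gamma_0'$, so that $z\in{\mathbb R}^{2m-1}$.

\subsection{A maximum principle}
\begin{theorem}\label{maximumprinciple}
Suppose $\gamma_0$ is standard and $f\geq0$ near $0$. Then $f=0$ near~$0$.
\end{theorem}
\begin{proof}
We shall find symmetric matrices $P(z)$, bounded and uniformly positive definite
for $z$ near $0$, and a constant $C$ such that
\begin{equation}\label{supersolution}
\tr\big(P(z)f''(z)\big)\leq C\delta,\quad\mbox{where }\delta=f(z)+|df(z)|.
\end{equation}
This says that $f$ is a supersolution of a uniformly elliptic linear operator
with bounded coefficients and zeroth order coefficient~$-C$. Since $f$ attains
its minimum value $0$ at the origin, the theorem will follow from Hopf's strong
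maximum principle~\cite[Theorem~3.5]{gt}, for which the coefficients need not be
continuous. In what follows, implied constants are independent of~$z$.

Let $\gamma=\gamma_z$ be the broken geodesic with coordinates $(z,0,0)$. At this
point $dE=O(\delta)$ and $E=1+O(\delta)$. By (\ref{first}) the velocity of
$\gamma$ jumps by $O(\delta)$ at each vertex, and hence its speed is everywhere
$1+O(\delta)$. Choose an orthonormal basis of $\gamma'(0+)^\perp$ depending
continuously on~$z$. Carry it round the loop, using parallel transport on each
segment and, at each vertex, the smallest rotation taking the incoming direction
to the outgoing one. Each such rotation is $\Id+O(\delta)$. As in
\S\ref{indexone}, we obtain $h_z\in{\mathrm{SO}}(N)$ and a piecewise continuous
family $R_z(t)$, with
\begin{equation}\label{almost}
\tr R_z\geq N+3-O(\delta).
\end{equation}
Let ${\mathcal H}_z$ and $I_z$ be the corresponding space of fields and quadratic
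form. As $z\to0$ the pair $(R_z,h_z)$ tends to the standard pair $(R_0,h_0)$.

A field $W\in{\mathcal H}_z$ defines a normal vector field $Y$ along $\gamma$
whose jumps at the vertices are $O(\delta)\sup|W|$. Let
$w_z(W)\in T_\gamma X$ have components $Y(t_i+)$. We can make $Y$ continuous,
keeping these values, by adding on each segment a vector field whose $C^1$ norm
is $O(\delta)\sup|W|$. Writing $w=w_z(W)$, we deduce from (\ref{second}) that
\begin{equation}\label{comparison}
\nabla^2E(w,w)\leq2I_z(W)+O(\delta)\|W\|_{H^1}^2.
\end{equation}
On the other hand, the covariant and coordinate Hessians differ by a term linear
in $dE$. So (\ref{splitting}) shows that, as bilinear forms on $T_\gamma X$,
\begin{equation}\label{coordinates}
\nabla^2E=f''(dz,dz)-2\,dp^2+2\,|dq|^2+O(\delta).
\end{equation}

Apply Proposition~\ref{balancing} to the functional $\lambda_z=dp\circ w_z$ on
${\mathcal H}_z$, with any choice of $A=A(z)$. We obtain $a=a(z)$ and a frame
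$(Z_\alpha)_{\alpha\geq1}$ of some type $\eta(z)$. The fields $T_aZ_\alpha$ are
bounded in $H^1$, so the vectors
\[v_\alpha=dz\big(w_z(T_aZ_\alpha)\big)\in{\mathbb R}^{2m-1}\]
are bounded. The term $dp^2$ in (\ref{coordinates}) vanishes on each
$w_z(T_aZ_\alpha)$. Combining (\ref{key}), (\ref{almost}), (\ref{comparison}),
and (\ref{coordinates}), we find that
\begin{equation}\label{normalpart}
\sum_{\alpha\geq1}f''(v_\alpha,v_\alpha)\leq-12|a|^2+O(\delta).
\end{equation}
Since $f''(z)$ and $\delta$ tend to $0$ with $z$, this also shows that
$a(z)\to0$.

One more vector is needed, for the direction along~$\gamma$. Let
$\tau\in T_\gamma X$ have components $\gamma'(t_i+)$. On each segment, the broken
Jacobi field with these vertex values differs from $\gamma'$ by $O(\delta)$ in
the $C^1$ norm. Moreover $\gamma'$ is parallel on each segment and is annihilated
by the Jacobi operator. Polarising (\ref{second}) therefore gives
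$\nabla^2E(\tau,\cdot)=O(\delta)$. Put $v_0=dz(\tau)$. Pairing $\tau$ with the
coordinate vector $(v_0,0,0)$ in (\ref{coordinates}) yields
$f''(v_0,v_0)=O(\delta)$. Together with (\ref{normalpart}), this proves
(\ref{supersolution}) for the bounded matrices
\[P(z)=\sum_{\alpha\geq0}v_\alpha\otimes v_\alpha.\]

It remains to see that $P(z)$ is uniformly positive definite near $0$. It is
enough to show that any sequence $z_j\to0$ has a subsequence along which $P(z_j)$
tends to a positive definite matrix. Pass to a subsequence along which $A(z_j)$,
the types $\eta(z_j)$, and the orthonormal bases defining the frames all
converge. The limit $A$ satisfies $e^{\pi A}=h_0$. Since $\Psi$ depends
continuously on $A$ and $a(z_j)\to0$, the fields $T_aZ_\alpha$ converge uniformly
on $[0,\pi]$ to a frame in ${\mathcal H}_0$, of type $\eta$ say. This frame lies
in $\ker\lambda_0$.

Now $\lambda_0$ vanishes on $\mathcal J$, because $w_0({\mathcal J})$ consists of
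null vectors. However $\lambda_0(e)\not=0$, because the Hessian is negative on
$w_0(e)$ by (\ref{comparison}). By Lemma~\ref{standard}, the kernel of
$\lambda_0\circ\Psi$ is therefore exactly $(e,0)^\perp$. As this kernel contains
$\eta^\perp$, we must have $\eta=\pm(e,0)$. By Lemma~\ref{standard} again, the
limiting frame spans~$\mathcal J$. Its image under $w_0$, together with the limit
of $\tau$, spans the null space at $\gamma_0$. Hence the limits of the $v_\alpha$
span ${\mathbb R}^{2m-1}$, as required.
\end{proof}

\section{The space of short loops}\label{global}
Since $M$ is simply-connected, $\Lambda$ is connected. We shall use the same
letter $E$ for the energy pulled back to a covering space.

\begin{theorem}\label{connected}
Suppose $M$ is not isometric to $\CP_n$. Then, for every connected finite
covering $\tilde\Lambda\to\Lambda$, the subset $\{E<1\}$ of $\tilde\Lambda$ is
connected.
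\end{theorem}
\begin{proof}
Take two points of this subset. They can be joined by a path on which $E<b$ for
some $b>1$. Let $X$ be as in \S\ref{broken} and let $\tilde X$ be its preimage in
$\tilde\Lambda$. Lifting the deformation retraction, we may assume that our two
points, $y_1$ and $y_2$, lie in $\tilde X$ and are joined by a path there. From
now on all sublevel sets are taken in~$\tilde X$.

Let $c<b$ be the infimum of those $c'$ for which $y_1$ and $y_2$ lie in the same
component of $\{E\leq c'\}$. A decreasing intersection of compact connected sets
is connected, so they lie in the same component of $\{E\leq c\}$. If $c<1$ there
is nothing more to prove. We shall assume that $c\geq1$ and show that $M$ is
isometric to~$\CP_n$.

By the choice of $c$, the two points lie in different components of $\{E<c\}$.
Let $U_1$ be the component containing $y_1$ and let $U_2$ be the union of the
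others. By Theorem~\ref{lengthbound}, critical points at level $c$ have positive
index. Hence every point at this level is in the closure of $\{E<c\}$, and so
$\{E\leq c\}=\overline U_1\cup\overline U_2$. It follows that
\[K=\overline U_1\cap\overline U_2\]
is a non-empty compact subset of $\{E=c\}$.

Suppose $x\in K$. Then $x$ is critical, since a regular point has a neighbourhood
that meets $\{E<c\}$ in a connected set. Use the coordinates (\ref{splitting}) on
a small box
\[V=\{|z|<\epsilon',\ |p|<2\epsilon,\ |q|<\epsilon\},\]
where $\epsilon'$ is chosen so that $|f|<\epsilon^2$ on it. Any point of
$V\cap\{E<c\}$ can be joined within this set to the sphere
\[\Sigma=\{z=0,\ |p|=\epsilon,\ q=0\}.\]
To do so, first shrink $q$ to $0$, then move $p$ along a ray from the origin
until $|p|=\epsilon$, and finally shrink $z$ to~$0$. As $V$ meets both $U_1$ and
$U_2$, so does $\Sigma$. Hence $\Sigma$ is disconnected and $x$ has index one.
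By Theorem~\ref{lengthbound}, we conclude that $c=1$ and that $x$ lies over a
standard geodesic.

If $f(z)<0$ for some $|z|<\epsilon'$, then the segment
$\{(z,p,0):|p|\leq\epsilon\}$ lies in $\{E<1\}$, and shrinking $z$ at its ends
joins the two points of $\Sigma$ within $\{E<1\}$. This is impossible, so
$f\geq0$. By Theorem~\ref{maximumprinciple} we may decrease $\epsilon'$ so that
$f=0$. Now $V\cap\{E<1\}$ has just the two components $\{p>|q|\}$ and
$\{p<-|q|\}$, one in $U_1$ and the other in~$U_2$. The closure of each contains
the disc
\[D=\{|z|<\epsilon',\ p=0,\ q=0\}.\]
Thus every $x\in K$ lies in an open disc $D\subset K$ of dimension $2m-1$.

Finally, consider the continuous map from $K$ to the unit tangent bundle $SM$
that sends a closed geodesic to its initial velocity. It is injective on each
such disc and $\dim SM=2m-1$. By invariance of domain its image is open. The
image is also compact and non-empty, and $SM$ is connected. Hence every unit
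vector is the initial velocity of a standard closed geodesic, and
Proposition~\ref{recognition} applies.
\end{proof}

\section{Proof of the main theorem}
We start with Theorem~\ref{sweepouts}. By Myers' theorem $M$ is compact. Take a
constant loop as basepoint in $\Lambda$. The evaluation fibration $\Lambda\to M$
has a section and $\pi_1(M)=0$. Therefore, regarding a based loop in $\Lambda$ as
a sweep-out gives an isomorphism $\pi_1(\Lambda)\cong\pi_2(M)$. This group is
abelian and finitely generated. Theorem~\ref{connected}, applied to the trivial
covering, shows that $\Lambda^{<1}$ is connected. If the image of
$\pi_1(\Lambda^{<1})$ in $\pi_1(\Lambda)$ were a proper subgroup, it would lie in
a proper subgroup of finite index. The preimage of $\Lambda^{<1}$ in the
corresponding covering would then be disconnected, contrary to
Theorem~\ref{connected}. So every class in $\pi_2(M)$ is represented by a
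sweep-out in $\Lambda^{<1}$, which proves Theorem~\ref{sweepouts}.

Now suppose $M$ is as in Theorem~\ref{maintheorem} and let $\tilde M$ be its
universal cover. If $\tilde M$ is not isometric to $\CP_n$, then some non-zero
class in $\pi_2(\tilde M)$ has a sweep-out with $\max E<1$. The minimax theorem
of Birkhoff, Lyusternik, and Fet (see~\cite{bott,klingenberg}) produces from it a
closed geodesic with $0<E<1$. This projects to a closed geodesic in $M$ of length
less than~$\pi$. If $\tilde M$ is isometric to $\CP_n$ but $M\not=\tilde M$, then
a shortest non-contractible loop in $M$ is a closed geodesic of length at most
$\pi/2$, the diameter of $\CP_n$. The only remaining possibility is that $M$ is
isometric to $\CP_n$, and Theorem~\ref{maintheorem} is proved.

Lastly, suppose $M$ is as in Corollary~\ref{lowdimensions}. A shortest
non-contractible loop would be a closed geodesic without interior conjugate
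points, so Myers' estimate would bound its length by
$\pi\sqrt{(m-1)/(m+2)}<\pi$. Hence $M$ is simply-connected. Unless $M$ is
isometric to $\CP_2$, Theorem~\ref{maintheorem} gives $\pi_2(M)=0$. Then $M$ is a
homotopy sphere by Poincar\'e duality, and the corollary follows from the
theorems of Freedman~\cite{freedman} and Smale~\cite{smale}.

\end{document}
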